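\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\MO}{MO(2)}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Constructing Smooth Branched Covers with Normal Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a smooth version of Alexander's theorem on branched covers. Every closed oriented smooth manifold of dimension $d\geq4$ admits a map to the $d$-sphere which is locally of the form $(z_1^{k_1},\dots,z_r^{k_r},t)$ with $z_i\in\CC$. Thus its ramification set has only normal crossings. The exponents can be taken to be primes at most $d/2$, and none of these primes can be omitted. Crossings can be avoided for all $d$-manifolds exactly if $d\leq7$. More generally, for any $\pi_1$-surjective map of large degree, a Riemann--Hurwitz formula in real $K$-theory is the only obstruction to prescribing the ramification up to simple components.
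\end{abstract}

\maketitle

\section{Introduction}

\noindent
Alexander~\cite{Al} showed that each closed oriented PL $d$-manifold covers the $d$-sphere with branching along the $(d-2)$-skeleton of a simplex. His map is built from a triangulation. Its singularities are as complicated as the links of that triangulation, and it disregards any smooth structure. One would prefer the local model known from Riemann surfaces, that is, the map $z\mapsto z^k$ times an identity map.

Up to dimension four this model suffices. Hilden~\cite{Hil} and Montesinos~\cite{Mo1} obtained all closed oriented $3$-manifolds by branching over links. Piergallini~\cite{Pi} and Iori~\& Piergallini~\cite{IP} obtained all closed oriented PL $4$-manifolds by branching over immersed, respectively embedded, surfaces. Witte~\cite{Wi} realized these covers as partial unfoldings of polytopal spheres. Targets other than the sphere are treated by Edmonds~\cite{Ed} for $d=3$, and by Bais, Piergallini~\& Zuddas~\cite{BPZ} for $4$-manifolds without $1$- and $3$-handles. In higher dimensions there are obstructions. Berstein~\& Edmonds~\cite{BE} found manifolds which do not cover the sphere with a submanifold as branching set, and Brand~\cite{Br} derived strong restrictions on the characteristic classes of those which do. For the corresponding cobordism questions see Stong~\cite{St} and Nagy~\cite{Na}.

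We show that in every dimension all obstructions disappear once \emph{products} of the classical model are admitted. Every closed oriented smooth $d$-manifold, with its given smooth structure, covers $\Sph^d$ by a smooth map which is locally $(z_1^{k_1},\dots,z_r^{k_r},t)$. More generally, every $\pi_1$-surjective map of degree at least $d^d$ is homotopic to such a cover (Theorem~\ref{thm:main}). We determine which prime exponents are needed, and in which dimensions crossings are needed. For $d=6$ and $d=7$ we obtain covers of the sphere branched over a transversally immersed submanifold, as Piergallini did for $d=4$. The existence of a bound on the number of sheets, which is listed as open for $d>4$ in~\cite{HKM}, is a by-product, and we do not try to optimize it.

The proof draws on several sources. For embedded ramification sets the Riemann--Hurwitz formula below goes back to Brand~\cite{Br}. To solve it we adapt the splitting theorem of Segal~\cite{Se} and Becker~\cite{Be}, with an induction modeled on the orthogonal form of Brauer's theorem used by Deligne~\cite{De}. To pass from bundles to maps we use the wrinkling theorem of Eliashberg~\& Mishachev~\cite{EM}, and also their idea of chopping a wrinkle into small ones. The correspondence between bands in the branching set and $2$-handles is taken from Montesinos~\cite{Mo2}. The wreath product argument in Lemma~\ref{lem:cancel} resembles arguments on Galois closures of generic projections; see Liedtke~\cite{Li}.

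\subsubsection*{Outline of the paper.}
The rest of this section introduces monomial branched covers, their ramification divisors, and the class $\rho(D)$ of a divisor in real $K$-theory. It ends with the formula $\rho(D)=[TM]-p^*[TN]$ for a cover $p:M\to N$.

Section~\ref{sec:construct} states the main result. There we prove that each solution $D$ of this equation occurs in a branched cover, provided the degree is large. Section~\ref{sec:divisor} does not depend on Section~\ref{sec:construct}. It shows that the equation always has a solution, and examines how simple a solution can be.

\subsection{Basic definitions and notations.}
Manifolds are smooth. Throughout, $M$ and $N$ are closed, connected and oriented of dimension $d\geq4$. Given a map $\sigma:A\to A'$ of real vector bundles over $V$ which is invertible outside a compact set, we write $[A,A',\sigma]\in KO_c(V)$ for its difference class. Let $\MO$ be the Thom space of the universal plane bundle $\gamma$, and let $\{M,\MO\}$ be the group of stable maps $M_+\to\MO$. Each such map lands in a finite subcomplex, so $K$-theory classes of $\MO$ matter only on finite subcomplexes.

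For a Euclidean plane bundle $L$ and $k\geq0$ let $L^k$ be the plane bundle associated to $L$ by the endomorphism of $O(2)$ which raises rotations to the $k$-th power and fixes complex conjugation. Thus $L^0=\RR\oplus\det L$. For $v\in L$ and $z\in L^b$ the product $v^az\in L^{a+b}$ is well defined; here $a$ may be negative if $v\neq0$. Hence $v\mapsto v^k$ induces a map $\Phi_k:\MO\to\MO$. With $v$ the tautological section we set
\[
\xi_k=[\gamma,\gamma^k,v^{k-1}]\quad\text{and}\quad\lambda=[\gamma,\gamma^0,v^{-1}]\quad\text{in }\widetilde{KO}(\MO).
\]
Since $\Phi_k^*\lambda=[\gamma^k,\gamma^0,v^{-k}]$, we have
\begin{equation}\label{eq:xi}
\xi_k=\lambda-\Phi_k^*\lambda.
\end{equation}

\subsection{The monomial branched cover.}
A smooth map between oriented $d$-manifolds is \emph{monomial} if in suitable oriented charts, centered at any given point and at its image, it reads
\[
\CC^r\times\RR^{d-2r}\to\CC^r\times\RR^{d-2r}:(z_1,\dots,z_r,t)\mapsto(z_1^{k_1},\dots,z_r^{k_r},t),
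\]
with $r\geq0$ and $k_i\geq2$. A monomial map $p:M\to N$ is open with finite fibers, and we call it a \emph{monomial branched cover}. Its critical set is the \emph{ramification set}. The image of the ramification set is the \emph{branching set}, and over its complement $p$ is a covering.

A \emph{divisor} $D$ in $M$ is a self-transverse immersion $R\to M$ of a closed $(d-2)$-manifold, with an \emph{index} $k\geq2$ attached to each component. The manifold $R$ need not be orientable. We denote the image by $|D|$ and call its local sheets \emph{branches}. At most $d/2$ branches pass through a point. The \emph{multiplicity} of $D$ is the largest product of the indices of the branches through one point. A divisor is \emph{simple} if it is embedded and all its indices equal~$2$. The ramification set of a monomial map, with the exponents as indices, is its \emph{ramification divisor}.

\begin{exmp}\label{ex:quadric}
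Let $Q$ be a non-degenerate quadratic form of index $i$ on $\RR^{d-1}$. For $c\neq0$ consider
\[
X_c=\{(w,y)\in\CC\times\RR^{d-1}:Q(y)-\operatorname{Re}w^2=c\}\to\RR^d:(w,y)\mapsto(y,\operatorname{Im}w^2).
\]
This is a double cover with simple ramification over $\{Q=c\}\times0$. The covers $X_{-1}$ and $X_1$ are isomorphic over the boundary of a large ball. The $X_c$ are the levels of a Morse function with one critical point, so replacing $X_{-1}$ by $X_1$ is the surgery given by an $(i+1)$-handle.

For $i=0$ two unbranched sheets are cut along a $(d-1)$-disc and glued crosswise. For $i=1$ the branching set of $X_{-1}$ consists of two discs, and the $2$-handle is attached along the preimage of the segment joining them.
\end{exmp}

\subsection{The ramification class.}
The Pontryagin--Thom construction turns the index $k$ part of a divisor $D$ into a stable map $\alpha_k\in\{M,\MO\}$. By transversality and immersion theory every stable map arises from an immersion; see Koschorke~\& Sanderson~\cite{KS}. We define the \emph{ramification class}
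\[
\rho(D)=\sum_k\alpha_k^*\xi_k\in KO(M).
\]

We need a description of this class by vector bundles. Let $j:V\to M$ be the restriction to the interior of an immersion of a compact $d$-manifold, and let $j_!:KO_c(V)\to KO(M)$ be induced by its stable Pontryagin--Thom collapse. Let $\sigma:A\to A'$ be a bundle map over $V$, invertible outside a compact set. Let $E$ be a bundle over $M$. Call a bundle map $\omega:j^*E\to A'$ \emph{jointly onto} if $E_x\to\bigoplus_{j(v)=x}A'_v$ is onto for each $x\in M$. In this case set
\[
E[\sigma]_x=\Bigl\{(e,(a_v))\in E_x\oplus\bigoplus_{j(v)=x}A_v\;:\;\omega_v(e)=\sigma_v(a_v)\text{ for all }v\Bigr\}.
\]
A point $v$ at which $\sigma$ is invertible may be dropped from this formula. So locally only a fixed finite set of sheets of $j$ is involved, and $E[\sigma]$ is a vector bundle.

\begin{lem}\label{lem:push}
We have $[E[\sigma]]-[E]=j_![A,A',\sigma]$.
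\end{lem}

\begin{proof}
After shrinking $V$ slightly, a jointly onto $\omega$ exists for any $A'$. Indeed, use a partition of unity on open sets on which $j$ is injective and $A'$ is trivial, with one trivial summand of $E$ for each set. Two choices $(E,\omega)$ and $(E',\omega')$ are connected by the jointly onto maps $(s\omega,(1-s)\omega')$ on $E\oplus E'$. Hence the left hand side depends only on $\sigma$. It is additive, homotopy invariant, and zero for invertible $\sigma$, so it defines a homomorphism $j_*:KO_c(V)\to KO(M)$. By construction $j_*$ is invariant under regular homotopies of $j$, commutes with external products by vector bundles, and is extension by zero if $j$ is an embedding.

Choose an embedding $i$ of the closure of $V$ in $\RR^{8m}$, and let $b\in\widetilde{KO}(\Sph^{8m})$ be the Bott class, supported in a small ball $B\subset\RR^{8m}$. The map $j\times\mathrm{id}:V\times B\to M\times\Sph^{8m}$ is regularly homotopic to the embedding $(v,s)\mapsto(j(v),s+i(v))$, which defines the Pontryagin--Thom collapse. Thus $j_*\xi\times b=(j\times\mathrm{id})_*(\xi\times b)=j_!\xi\times b$ for all $\xi$, and Bott periodicity gives $j_*=j_!$.
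\end{proof}

\subsection{The Riemann--Hurwitz formula.}
A \emph{monomial atlas} is an open cover of $M$ with monomial maps $\mu_a:U_a\to\RR^d$, such that locally on overlaps $\mu_b=\phi\circ\mu_a$ for a local diffeomorphism $\phi$. The germs $\phi$ are unique since $\mu_a$ is open. Their differentials define an oriented bundle $E$ of rank $d$, and the $d\mu_a$ define a bundle map $\delta:TM\to E$. The atlas has a ramification divisor $D$, and $\delta$ is invertible outside $|D|$.

\begin{prop}\label{prop:RH}
Every monomial atlas satisfies $[TM]-[E]=\rho(D)$. In particular, the ramification divisor of a monomial branched cover $p:M\to N$ satisfies
\[
\rho(D)=[TM]-p^*[TN].
\]
\end{prop}

\begin{proof}
Let $\nu$ be the normal bundle of $R$. Consider two monomial charts in which a given branch is $\{z=0\}$, respectively $\{z'=0\}$, with target coordinates $w=z^k$ and $w'=z'^k$. Expand
\[
z'=cz+c'\bar z+O(|z|^2),\qquad w'=aw+a'\bar w+O(|w|^2).
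\]
Comparing terms of degree $k$ in $w'=z'^k$ gives $cc'=0$, $a=c^k$ and $a'=c'^k$. So $\nu$ has a conformal structure, in which we fix a metric, and along $R$ the forms $dw$ define a bundle map $E\to\nu^k$.

Let $j:V\to M$ immerse an open disc bundle of $\nu$ as a tubular neighborhood, and pull back $\nu$ and $\nu^k$ to $V$. In each chart $dw$ extends the above map to a map $\omega:j^*E\to\nu^k$. Since $dw\circ\delta=kz^{k-1}dz$, the map $\zeta=v^{1-k}\omega\delta:j^*TM\to\nu$ extends continuously over the zero section, where it is $k$ times the projection. These properties survive convex combinations, so a partition of unity yields a global $\omega$ with the same properties.

The forms $dw_i$ of the branches through a point are jointly onto, so $\omega$ is jointly onto if $V$ is thin. Put $\sigma=v^{k-1}:\nu\to\nu^k$. Then $(\delta,\zeta)$ maps $TM$ to $E[\sigma]$. At the center of a monomial chart the fiber of $E[\sigma]$ is $\bigcap_i\ker dw_i\oplus\bigoplus_i\nu_i$, and the map is $(dt,k_1dz_1,\dots,k_rdz_r)$. Hence $TM\cong E[\sigma]$, and Lemma~\ref{lem:push} applies. Finally, a cover $p$ pulls back the charts of $N$ to a monomial atlas with $E=p^*TN$.
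\end{proof}

\section{Constructing Monomial Branched Covers}
\label{sec:construct}

\noindent
In this section $f:M\to N$ is a continuous map of degree $n$ which is surjective on fundamental groups. Our main result is the following.

\begin{thm}\label{thm:main}
If $n\geq d^d$, then $f$ is homotopic to a monomial branched cover all of whose indices are primes at most $d/2$.
\end{thm}

It rests on a converse to Proposition~\ref{prop:RH}.

\begin{thm}\label{thm:realize}
Let $K\geq2$, and let $D$ be a divisor in $M$ of multiplicity at most $K$ with
\begin{equation}\label{eq:RH}
\rho(D)=[TM]-f^*[TN].
\end{equation}
If $n\geq3^{d+1}+Kd/2$, then $f$ is homotopic to a monomial branched cover whose ramification divisor is the disjoint union of $D$ and a simple divisor. If $D$ is embedded, the branching set can be made a self-transversally immersed submanifold.
\end{thm}

Theorem~\ref{thm:solve} will provide a solution of~\eqref{eq:RH} whose indices are primes at most $d/2$. Its multiplicity is at most $(d/2)^{d/2}$, and $3^{d+1}+(d/2)^{d/2+1}\leq d^d$ for $d\geq4$. So Theorem~\ref{thm:main} follows.

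We now describe the construction which proves Theorem~\ref{thm:realize}. Its four steps are carried out afterwards in Lemmas~\ref{lem:start} to~\ref{lem:cancel}. The intermediate maps preserve the orientation everywhere, at the price of being discontinuous. A \emph{slit map} $g:M\to N$ is a monomial map on the complement of finitely many disjoint $(d-1)$-discs, the \emph{slits}, which near each slit has the form
\begin{equation}\label{eq:slit}
g(y,z)=\begin{cases}(y,z+\tau(y))&\text{for }z<0,\\ (y,z)&\text{for }z>0.\end{cases}
\end{equation}
Here $(y,z)\in\RR^{d-1}\times\RR$ is an oriented chart in which the slit is $\Delta\times0$ for a smooth convex disc $\Delta$. The \emph{jump} $\tau\geq0$ is a smooth function supported in the interior of $\Delta$. The values are read in an oriented chart $(y,t)$ of $N$ containing the \emph{lens}
\[
\Lambda=\{(y,t):y\in\Delta,\ 0\leq t\leq\tau(y)\}.
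\]
Opening each slit and inserting a copy of its lens, which is then mapped with reversed orientation, gives a continuous map $M\to N$. Degrees and homotopies of slit maps refer to this map. A point of $M$ is \emph{regular} if it lies neither on a slit nor in the ramification set. A \emph{sheet} over an open ball $\beta\subset N$ is an open set of regular points which is mapped diffeomorphically onto $\beta$.

We also allow the source to change. Call a slit map $g:M'\to N$ \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] $M'$ is the upper boundary of an oriented cobordism obtained from $M\times[0,1]$ by attaching $1$-handles away from $|D|$.
\item[(ii)] The maps $f$ and $g$ extend over this cobordism.
\item[(iii)] The ramification divisor of $g$ is the disjoint union of $D$ and a simple divisor.
\end{enumerate}

Lemma~\ref{lem:start} uses~\eqref{eq:RH} to produce an admissible slit map. By Lemma~\ref{lem:generic} we may assume that it has many sheets over each small ball, however many slits there are. Lemma~\ref{lem:slit} uses these sheets to remove one slit. Alternating these two steps we arrive at an admissible map without slits. Lemma~\ref{lem:cancel} then cancels the $1$-handles. If $D$ is embedded, one more application of Lemma~\ref{lem:generic} gives the last claim of Theorem~\ref{thm:realize}.

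The first step needs two results from the literature. By Hirsch~\cite{Hir}, an injective bundle map $TS\to TN$ with $\dim S<\dim N$ is homotopic, through such maps, to the differential of an immersion. This also holds relative to a closed set near which it is a differential already. The second result is the equidimensional case of the wrinkling theorem.

\begin{thm}[{Eliashberg \& Mishachev~\cite[Theorem 1.5A]{EM}}]\label{thm:EM}
Let $g:X\to N$ be a map of oriented $d$-manifolds and $F:TX\to g^*TN$ an oriented isomorphism. Assume $F=dg$ near a closed set $C$ with relatively compact complement. Then $g$ is homotopic relative to $C$ to a smooth map which is an orientation preserving local diffeomorphism outside finitely many disjoint closed balls in $X\setminus C$. Near each of these balls the map is given in suitable charts by the \emph{wrinkle}
\[
(y,z)\mapsto(y,\varphi(y,z)),\qquad\varphi(y,z)=z^3+3(|y|^2-1)z,
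\]
and the ball is $\{|y|^2+z^2\leq1\}$.
\end{thm}

\begin{lem}\label{lem:start}
There is an admissible slit map $M\to N$.
\end{lem}

\begin{proof}
\emph{An atlas with divisor $D$.} Let $S_r$ be the set of points lying on exactly $r$ branches. Locally its normal bundle is the sum $\nu_1\oplus\dots\oplus\nu_r$ of the normal bundles of these branches. By descending induction on $r$ we choose metrics on the $\nu_i$ and a tubular neighborhood of $S_r$ in which the branches are the subbundles $\{z_i=0\}$. The choices for the deeper strata induce, by linear projection, a choice for $S_r$ outside a compact subset. To extend it, extend the metrics and the retraction onto $S_r$, and patch the normal coordinates $z_i$ by a partition of unity. Finally shrink the neighborhoods so that they overlap only where one is induced by the other.

On the neighborhood of $S_r$ let $\mu_r$ be the map $(z_i)\mapsto(z_i^{k_i})$ to the total space $Y_r$ of $\bigoplus\nu_i^{k_i}$. On overlaps two of these maps differ by raising non-zero coordinates to powers. So together with the charts of $M\setminus|D|$ they define a monomial atlas. Its bundle $E$ is stably isomorphic to $f^*TN$ by Proposition~\ref{prop:RH} and~\eqref{eq:RH}.

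\emph{An unstable isomorphism.} The group $\pi_d(BSO(d))$ acts on oriented bundles of rank $d$ by modification over a ball. By obstruction theory $f^*TN$ is obtained from $E$ by a multiple of the class $\mathfrak t$ of $T\Sph^d$. This class generates the kernel of stabilization. It has order at most two if $d$ is odd, and Euler number two if $d$ is even.

A small simple component, added to $D$ inside a ball disjoint from $|D|$, also modifies $E$ by an element of $\pi_d(BSO(d))$. For an unknotted sphere this element is $\mathfrak t$, because the standard double cover $\Sph^d\to\Sph^d$ pulls $\mathfrak t$ back to $2\mathfrak t$. For $d$ even consider also the boundary $\Sigma$ of a handlebody with two $1$-handles in $\RR^{d-1}\subset\RR^d$. Its Pontryagin--Thom class vanishes, so its element is stably trivial by Proposition~\ref{prop:RH}. A vector field of the form $(\eta,z)$ on $\Sigma\times\CC$ is sent by $\delta$ to $(\eta,2z^2)$. So the Euler number changes by $\chi(\Sigma)=-2$, and the element is $-\mathfrak t$. After adding such components, which is allowed by~(iii), there is an oriented isomorphism $F:E\to f^*TN$. For the rest of this proof we count them as part of $D$.

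\emph{The map near the divisor.} Call the pair $(f,F)$ \emph{holonomic} on an open set if locally on that set $f=\bar f\circ\mu$ and $F=d\bar f$, with $\mu$ in the atlas. Suppose the pair is holonomic near all $S_s$ with $s>r$, where $r\geq1$. Along $S_r$ we have $E=TY_r$. By Hirsch's theorem we can deform the restriction of $(f,F)$ to $S_r$, fixing it near the deeper strata, until $F|TS_r$ is the differential of an immersion. Then $F$ identifies $Y_r$ with a normal bundle of this immersion. Hence the immersion extends to a local diffeomorphism $\bar f$ near the zero section of $Y_r$, with $d\bar f=F$ along $S_r$, which agrees with the given one near the deeper strata. By homotopy extension we may assume $(f,F)=(\bar f\circ\mu_r,d\bar f)$ near $S_r$. By induction the pair becomes holonomic near $|D|$.

\emph{From wrinkles to slits.} Apply Theorem~\ref{thm:EM} to $F\circ\delta$ on $M\setminus|D|$. For each wrinkle choose a smooth function $b\geq0$, supported near the unit ball and uniformly close to $\max(-\partial_z\varphi,0)$, with $\partial_z\varphi+b>0$. Set
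\[
\varphi_-(y,z)=\varphi(y,z)+\int_{-\infty}^zb(y,s)\,ds,\qquad\varphi_+(y,z)=\varphi(y,z)-\int_z^\infty b(y,s)\,ds.
\]
Replace $\varphi$ by $\varphi_-$ for $z<0$ and by $\varphi_+$ for $z>0$. The map changes only near the ball, and its values stay in the target chart. Both functions have positive $z$-derivative, and $\tau=\varphi_--\varphi_+\geq0$ depends only on $y$. In the vertical coordinates $\varphi_+(y,z)-\varphi_+(y,0)$ on the source and $t-\varphi_+(y,0)$ on the target the new map has the form~\eqref{eq:slit}.
\end{proof}

\begin{lem}\label{lem:generic}
An admissible slit map $g$ can be perturbed, keeping its slits and its ramification divisor, so that each point of $N$ has at least $7\cdot3^{d-1}$ regular preimages. If the ramification divisor is embedded, we may also assume that $g$ restricts to a self-transverse immersion on it.
\end{lem}

\begin{proof}
Let $Z$ be the ramification set. Cover it by finitely many open polydiscs, each contained in a larger concentric closed polydisc of a monomial chart. Fix a metric, and $\eta>0$ such that every closed $\eta$-ball centered on $Z$ lies in one of the smaller polydiscs. On each larger polydisc $g$ has degree at most $K$, and local degrees of monomial maps are positive. So for each monomial map close to $g$, the local degrees at the points of one fiber in one such $\eta$-ball add up to at most $K$.

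Next choose finitely many open polydiscs $U_a$ in monomial charts, of diameter less than $\eta$, and vector fields $v_a$ on $N$ with compact support in $g(U_a)$. Let $\tilde v_a$ equal $v_a\circ g$ on $U_a$ and zero elsewhere. This section is smooth since $U_a\to g(U_a)$ is proper. We arrange that the $\tilde v_a(x)$ span $T_{g(x)}N$ for all $x\in Z$. For small $s=(s_a)$ the map $g_s=\exp_g(\sum s_a\tilde v_a)$ is locally $g$ followed by a diffeomorphism, so it is monomial with the same divisor.

Consider $m$-tuples of points on the branches with mutual distances greater than $\eta$. On these the map $(s,x_1,\dots,x_m)\mapsto(g_s(x_i))_i$ is a submersion. By Sard's theorem it is transverse to the diagonal of $N^m$ for almost every fixed $s$. For such $s$ it misses the diagonal if $m(d-2)<(m-1)d$, that is, if $m>d/2$. Hence the critical points in any fiber lie in at most $d/2$ of the $\eta$-balls, and their local degrees add up to at most $Kd/2$. If the divisor is embedded and $\eta$ and $s$ are small, then $g_s|Z$ is an embedding on each $\eta$-ball, and we have obtained self-transversality.

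Near each slit we may compose $g$ with a small diffeomorphism of $N$, cutting off in the regular part. The top and the bottom of a lens are hypersurfaces. So after a generic choice no point lies on the top or bottom of more than $d$ lenses.

A generic point of $N$ has at least $n$ preimages, since the inserted lenses count negatively. Let generic points converge to a given $q\in N$. At most $Kd/2$ of their preimages converge to critical points, and at most $2d$ converge to slits. The others converge to distinct regular preimages of $q$, and $n-Kd/2-2d\geq3^{d+1}-2d\geq7\cdot3^{d-1}$.
\end{proof}

\begin{lem}\label{lem:slit}
If an admissible slit map as in Lemma~\ref{lem:generic} has a slit, then there is an admissible slit map with one slit fewer.
\end{lem}

\begin{proof}
\emph{Chopping the slit.} Use the coordinates~\eqref{eq:slit}, with the maximum norm on $\RR^{d-1}$. Rescale $z$ and $t$ so that $\tau$ has Lipschitz constant at most $1/4$. By compactness of $N$ the slit has a neighborhood $U$ such that each sufficiently small ball in $N$ has $7\cdot3^{d-1}$ disjoint sheets outside $U$.

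Let $\eps>0$ be small. For $a\in\ZZ^{d-1}$ choose a smooth convex disc $\Delta_a$ in the cube $\{|y-\eps a|<\eps\}$, and a partition of unity $\psi_a$ supported in the interiors of these discs. Choose smooth functions $\chi_1=0,\chi_2,\chi_3,\dots$ on $[0,\infty)$ with
\[
\min(s,(m-1)\eps)\leq\chi_m(s)\leq\min(s,m\eps).
\]
Then $\tau$ is the sum of the non-negative functions $\psi_a\cdot(\chi_{m+1}\circ\tau-\chi_m\circ\tau)$. List those which are not zero as $\tau_1,\dots,\tau_L$, in order of non-decreasing $m$. Choose levels $0>z_1>\dots>z_L>-\eps/2$, and replace $g$ near the slit by
\[
(y,z)\mapsto\Bigl(y,\;z+\sum_{l\,:\,z_l>z}\tau_l(y)\Bigr).
\]
This changes $g$ only in $U$, and it preserves the homotopy class. If $\tau_l$ belongs to the pair $(a,m)$, the new map has the slit $\Delta_a\times z_l$ with jump $\tau_l$. Its lens $\Lambda_l$ lies between the graphs of $z_l+\tau_1+\dots+\tau_{l-1}$ and $z_l+\tau_1+\dots+\tau_l$ over $\Delta_a$.

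Since $\tau_l\neq0$, we have $\tau>(m-1)\eps$ somewhere on $\Delta_a$, and hence $\tau>(m-\frac32)\eps$ on all of $\Delta_a$. Both partial sums lie between $\chi_m\circ\tau$ and $\chi_{m+1}\circ\tau$. Therefore $\Lambda_l$ is contained in the box
\[
\beta_l=\{|y-\eps a|<\eps,\ |t-\eps m|<2\eps\}.
\]
Each box meets fewer than $7\cdot3^{d-1}$ other boxes. Intersections of boxes are connected, so a sheet over one box meets at most one of the disjoint sheets over another. Thus we can choose, one after the other, pairwise disjoint sheets $\tilde\beta_l$ over the $\beta_l$, all outside $U$.

\emph{Closing the small slits.} For each $l$ cut the source along the $l$-th small slit, and remove from $\tilde\beta_l$ its copy of $\Lambda_l$. The lower side of the slit approaches the top of $\Lambda_l$ from below. Glue it to the part of $\tilde\beta_l$ above the lens. The upper side of the slit approaches the bottom of $\Lambda_l$ from above. Glue it to the part of $\tilde\beta_l$ below the lens. Along both open seams the map to $N$ is a local homeomorphism, and we use it to define the smooth structure there. Near $\partial\Delta_a$ the jump vanishes, so two sheets have been glued crosswise along a half hyperplane. We complete the manifold by one copy of $\partial\Delta_a$, along which the map has the model $z\mapsto z^2$. The slit is gone, and the divisor has gained a disjoint simple sphere.

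Performing this gluing with the jumps $s\tau_l$, $0\leq s\leq1$, yields a smooth family of closed manifolds. For $s=0$ it is the case $i=0$ of Example~\ref{ex:quadric}. So the source changes by a $1$-handle attached away from $|D|$. The parts removed and inserted are mapped into the contractible box $\beta_l$, so the map extends over the handle.
\end{proof}

\begin{lem}\label{lem:cancel}
If there is an admissible map $p:M'\to N$ without slits, then $f$ is homotopic to a monomial branched cover $M\to N$ satisfying~{\rm(iii)}.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:generic} we may assume that each point has a regular preimage. Choose an evenly covered ball $\beta\subset N$ and number its sheets $1,\dots,n$. Choose $n-1$ disjoint $(d-1)$-discs in $\beta$, and glue the sheets $i$ and $i+1$ crosswise along the $i$-th disc. This preserves admissibility, and each point still has a regular preimage. Now $p^{-1}(\beta)$ is simply connected and can serve as the base point of
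\[
\Gamma=\pi_1(M'\setminus|D|).
\]
Let $B$ be the branching set and $G=\pi_1(N\setminus B,q)$, where $q\in\beta$ lies on none of the discs. The sets $B$ and $p^{-1}(B)$ are countable unions of smooth images of $(d-2)$-manifolds, so generic paths avoid them. The $n$ lifts of a loop $h\in G$ define a permutation and \emph{entries} $h_1,\dots,h_n\in\Gamma$. This is a homomorphism from $G$ to the wreath product $\Gamma\wr\Sym_n$. Let $P\subset\Gamma^n$ be the image of the loops with trivial permutation, and set
\[
\Gamma_0=\{c_1:c\in P,\ c_2=1\}.
\]

\emph{We claim that $\Gamma_0$ contains the kernel of $p_*:\Gamma\to\pi_1(N)$.} Loops in $\beta$ realize all permutations with trivial entries. Hence $P$ is invariant under permuting coordinates, and the entries of any $h\in G$ form an element of $P$. Every element of $\Gamma$ occurs as an entry, namely of the projection of a generic representative. So the first projection $P\to\Gamma$ is onto, and $\Gamma_0$ is normal in $\Gamma$. For $c\in P$ let $c'$ arise by exchanging the first and third entries. The second entry of $cc'^{-1}$ is trivial, so $c_1c_3^{-1}\in\Gamma_0$. By symmetry all entries of a loop agree modulo $\Gamma_0$, and their common value defines a homomorphism $\kappa:G\to\Gamma/\Gamma_0$.

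By subdividing a null-homotopy, any loop in the kernel of $G\to\pi_1(N)$ becomes a product of conjugates of loops lying in small balls. Each small ball has a sheet. So each of these factors has a trivial entry and is killed by $\kappa$. Now let $c\in\ker p_*$ be an entry of $h$. Then $h$ is null-homotopic in $N$, so $\kappa(h)=1$ and $c\in\Gamma_0$. This proves the claim.

The group $\Gamma$ is the free product of $\pi_1(M\setminus|D|)$ and a free group with one generator $t_i$ for each $1$-handle. The first factor maps onto $\pi_1(M)$ and hence onto $\pi_1(N)$. So there are $b_i\in\pi_1(M\setminus|D|)$ with $t_ib_i\in\ker p_*$. By the claim there is a loop $h^i\in G$ with trivial permutation whose first two entries are $t_ib_i$ and $1$.

Let $\Sigma\subset\beta$ be the branching sphere which joins the sheets $1$ and $2$. Run from $\Sigma$ to $q$ inside $\beta$ without crossing the discs, then along $h^i$, and then back to $\Sigma$. After a perturbation these paths are disjoint embedded arcs which meet $B$ only in their end points, and are normal to $\Sigma$ there. The two lifts of the $i$-th arc starting at the ramification point form an embedded circle $C_i$ in the class $t_ib_i$.

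Identify a neighborhood of the arc with a neighborhood of the segment in the case $i=1$ of Example~\ref{ex:quadric}, respecting the normal coordinates along the two branching discs. The component of its preimage containing $C_i$ is then the double cover $X_{-1}$. Replace it by $X_1$. This attaches a $2$-handle along $C_i$, over which the map extends, and it alters only the simple part of the divisor.

Since $d\geq4$, homotopic links in $M'\setminus|D|$ are isotopic. So the $C_i$ are isotopic to circles of which the $i$-th runs once over the $i$-th $1$-handle and misses the others. Whatever the framings are, all handles cancel, and they do so away from $|D|$. The total cobordism is therefore $M\times[0,1]$, with the given product structure near $|D|$. Its map to $N$ is the required homotopy.
\end{proof}

This completes the proof of Theorem~\ref{thm:realize}. There are maps $M\to\Sph^d$ of every degree, so Theorem~\ref{thm:main} yields the smooth version of Alexander's theorem.

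\begin{cor}\label{cor:sphere}
For $d\geq4$ and every $n\geq d^d$, each closed connected oriented smooth $d$-manifold is an $n$-fold monomial branched cover of $\Sph^d$ whose indices are primes at most $d/2$.
\end{cor}

In low dimensions we apply Theorem~\ref{thm:realize} to the embedded divisor of Proposition~\ref{prop:seven}.

\begin{cor}\label{cor:seven}
For $4\leq d\leq7$ and every $n\geq3^{d+1}+3d/2$, each closed connected oriented smooth $d$-manifold is an $n$-fold cover of $\Sph^d$ branched over a self-transversally immersed submanifold. The ramification set is embedded, and the only singular local models are $z\mapsto z^2$ and $z\mapsto z^3$ times an identity map.
\end{cor}

Proposition~\ref{prop:sharp} will show that the primes in Corollary~\ref{cor:sphere} and the range of dimensions in Corollary~\ref{cor:seven} are best possible. One natural strengthening remains undecided.

\begin{rem}
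The normal crossings in Corollary~\ref{cor:sphere} are those of the ramification set in the source. Near a crossing each branch is itself a branched cover of its image, and its sheets may have different images further away. So for $d\geq8$ we do not prove that the branching set in the target is an immersed submanifold.
\end{rem}

\begin{quest}
Is every closed oriented smooth manifold of dimension $d\geq8$ a cover of $\Sph^d$ branched over a self-transversally immersed submanifold?
\end{quest}

\section{Choosing the Divisor}
\label{sec:divisor}

\noindent
Segal~\cite{Se} and Becker~\cite{Be} proved that real $K$-theory is generated by the universal plane bundle under stable maps. We need the corresponding fact for oriented bundles and the classes $\xi_k$.

\begin{thm}\label{thm:solve}
For every continuous map $f:M\to N$ there is a divisor $D$ with $\rho(D)=[TM]-f^*[TN]$ whose indices are primes at most $d/2$.
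\end{thm}

We first treat the class $\lambda$.

\begin{lem}\label{lem:lambda}
Every $x\in KO(M)$ of rank zero with $w_1(x)=0$ equals $\alpha^*\lambda$ for some $\alpha\in\{M,\MO\}$.
\end{lem}

\begin{proof}
For a closed manifold $X$ let $I(X)\subset KO(X)$ be the group of all classes $\alpha^*\lambda$. These groups are preserved by pull-back along stable maps. We show by induction on $r$, for all $X$ at once, that a bundle $E$ of rank $r\geq1$ satisfies
\[
E\equiv\det E+(r-1)\pmod{I(X)}.
\]
This implies the lemma. The case $r=1$ is trivial. For $r=2$ the classifying map followed by the zero section pulls $\lambda$ back to $E-\det E-1$.

Let $r\geq3$ and $m=\lfloor r/2\rfloor$. The normalizer $H$ of a maximal torus of $O(r)$ is $O(2)\wr\Sym_m$, times $O(1)$ if $r$ is odd, and $O(r)/H$ has Euler characteristic one. Let $q:X'\to X$ be the bundle with fiber $O(r)/H$ associated to $E$. By Becker~\& Gottlieb~\cite{BG} there is a stable map $X_+\to X'_+$ whose composition with $q$ acts on homology as multiplication by this Euler characteristic. Hence $q$ has a stable section, and it suffices to treat $q^*E$.

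Apart from a line summand if $r$ is odd, $q^*E$ is the direct image $c_*L$ of a plane bundle $L$ under an $m$-fold covering $c$ of $X'$. By Lemma~\ref{lem:push} with $A'=0$, the map $c_*$ is induced by a stable map. So the case $r=2$ gives $c_*L\equiv c_*\det L+c_*1$. Both sides have the same determinant, which corresponds to the product of the determinants of the $m$ factors $O(2)$. The two summands on the right have rank $m<r$. By induction $q^*E$ is congruent to a sum of $r$ line bundles with the same determinant as $q^*E$. Finally, $a+b\equiv ab+1$ for line bundles $a$ and $b$, again by the case $r=2$.
\end{proof}

Let $u\in H^4(\MO;\ZZ)$ be the product of the twisted Thom class and the twisted Euler class. After inverting $2$, the powers $u^j$ with $j\geq1$ form a basis of the reduced cohomology, we have $\Phi_k^*u=k^2u$, and the total Pontryagin class of $\lambda$ is $1+u$. Let $s_j$ be the $j$-th power sum of the Pontryagin roots, an additive class of degree $4j$. Rationally it is a multiple of a component of the Chern character, and so it commutes with stable maps. Hence in rational cohomology
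\begin{equation}\label{eq:sj}
s_j(\alpha^*\lambda)=\alpha^*(u^j)\qquad\text{and}\qquad s_j(\rho(D))=\sum_k(1-k^{2j})\,\alpha_k^*(u^j).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Put $\mathcal A=\{M,\MO\}$. By Lemma~\ref{lem:lambda} there is $\alpha\in\mathcal A$ with $\alpha^*\lambda=[TM]-f^*[TN]$. We show that $\alpha=\sum_k(1-\Phi_k)\alpha_k$ for suitable $\alpha_k\in\mathcal A$, where $k$ runs over the primes at most $d/2$. Representing the $\alpha_k$ by immersions in general position then gives the divisor, by~\eqref{eq:xi}. Membership in a subgroup of $\mathcal A$ can be tested after localizing at each prime $\ell$.

Let $\ell\leq d/2$. The map $\Phi_\ell$ multiplies the twisted Thom class by $\ell$, so it vanishes on $\widetilde H^*(\MO;\FF_\ell)$. Therefore $1-\Phi_\ell$ is an $\ell$-local stable equivalence, and it maps $\mathcal A_{(\ell)}$ onto itself.

Let $\ell>d/2$, so that $\ell$ is odd. The stable stems in degrees $0<i<2\ell-3$ vanish $\ell$-locally. Hence the $\ell$-local stable Hurewicz map of $\MO$ is bijective up to degree $2\ell>d$, and the classes $u^j$ give an isomorphism
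\[
\mathcal A_{(\ell)}\cong\bigoplus_{0<4j\leq d}H^{4j}(M;\ZZ_{(\ell)}).
\]
On the $j$-th summand $1-\Phi_k$ is multiplication by $1-k^{2j}$. Note that $2j\leq d/2<\ell$. We distinguish two cases.

(i) Let $2j<\ell-1$. If $k^{2j}\equiv1\pmod\ell$ held for all primes $k\leq d/2$, then the polynomial $X^{2j}-1$ would have the $2j+1$ distinct roots $-1,1,2,\dots,2j$ in $\FF_\ell$. So one of the numbers $1-k^{2j}$ is a unit, and the whole summand is reached.

(ii) Let $2j=\ell-1$. Since $(\ell-1)^{\ell-1}\equiv1+\ell\pmod{\ell^2}$, there is a prime $k$ dividing $\ell-1$ for which $1-k^{2j}$ is not divisible by $\ell^2$. So it suffices to show that $\alpha^*(u^j)$ is divisible by $\ell$. The first formula in~\eqref{eq:sj} holds over $\ZZ_{(\ell)}$ here. Indeed, in degree $4j=2\ell-2$ the universal example $\Omega^\infty\Sigma^\infty\MO$ has the $\ell$-local cohomology of $\prod_iK(\ZZ,4i)$, which is torsion free. Thus $\alpha^*(u^j)=s_j(TM)-f^*s_j(TN)$. By Wu's theorem the Steenrod power $P^1:H^{d-4j}(M;\FF_\ell)\to H^d(M;\FF_\ell)$ is multiplication by $s_j(TM)$; see~\cite[\S19]{MS}. This operation vanishes because $d-4j\leq1$. By Poincar\'e duality $s_j(TM)\equiv0\pmod\ell$, and the same holds for $N$.
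\end{proof}

An embedded divisor corresponds to honest maps $M\to\MO$ with disjoint supports. If the target is a sphere of dimension at most seven, such maps can be found.

\begin{prop}\label{prop:seven}
For $d\leq7$ there is an embedded divisor $D$ in $M$ with indices in $\{2,3\}$ and $\rho(D)=[TM]-d$.
\end{prop}

\begin{proof}
\emph{The classes reached with index $2$.} Identify $\widetilde H^*(\MO;\FF_2)$ with the ideal $(b)\subset\FF_2[a,b]$, where $a=w_1(\gamma)$ and $b=w_2(\gamma)$. Then $w(\xi_2)=(1+a+b)/(1+a)$, that is, $w_i(\xi_2)=a^{i-2}b$ for $i\geq2$. Hence $\theta=w_2w_4+w_3^2$ vanishes on $\xi_2$. So does $p_1$ modulo $3$, since $p_1(\xi_2)=-3u$ after inverting $2$. Let $Y$ be the homotopy fiber of
\[
(\theta,p_1):BSO\to K(\ZZ/2,6)\times K(\ZZ/3,4).
\]
Then $\xi_2$ lifts to a map $\MO\to Y$ of simply connected spaces. We check that it induces isomorphisms on $H^i(\,\cdot\,;\FF_\ell)$ for $i\leq7$ and all primes $\ell$, so that it is $7$-connected.

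For $\ell$ odd both spaces have reduced cohomology only in degree $4$ in this range. A generator for $Y$ is $p_1$ if $\ell>3$ and $p_1/3$ if $\ell=3$, and it pulls back to a generator. For $\ell=2$ the Wu formulas give
\[
\Sq^1\theta=w_2w_5+w_3w_4,\qquad\Sq^2\theta=w_2w_6+w_3w_5.
\]
In particular $\Sq^2\theta$ and $w_2\theta$ are linearly independent. By the Serre spectral sequence, $H^*(Y;\FF_2)$ agrees with $H^*(BSO;\FF_2)/(\theta,\Sq^1\theta)$ up to degree $7$. In degrees $2,\dots,7$ it has dimensions $1,1,2,2,3,3$, as has the ideal $(b)$. The map to $(b)$ is onto, hence bijective in these degrees.

It follows that an oriented class $x\in KO(M)$ of rank zero with $\theta(x)=0$ and $p_1(x)\equiv0\pmod3$ is the pull-back of $\xi_2$ under a map $M\to\MO$. It also follows that $\pi_2(\MO)=\ZZ/2$ and $\pi_3(\MO)=0$.

\emph{The class $\theta(TM)$ vanishes.} The total Wu class of $M$ is $1+w_2$, so $w_4=w_2^2$. For $y\in H^{d-6}(M;\FF_2)$ we have $\Sq^2y=0$, and hence $yw_2^3=\Sq^2(yw_2^2)=yw_3^2$. By Poincar\'e duality $\theta(TM)=w_2^3+w_3^2=0$.

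\emph{Correcting $p_1$ with index $3$.} A standard projective plane $\RR P^2\subset\RR^4$ has normal Euler number $\pm2$. With index $3$ it defines a class $e\in\widetilde{KO}(\Sph^4)$ with $p_1(e)=\pm16$. So $e$ is eight times a generator, and $w(e)=1$. For each $c\in H^4(M;\ZZ)$ there is a map $h:M\to\Sph^4$ pulling the generator back to $4c$. To see this, realize $c$ on the $5$-skeleton and compose twice with a map of degree two, which annihilates $\pi_5(\Sph^4)$ and $\pi_6(\Sph^4)$. With $c=\pm p_1(M)$ and the right sign, $x=[TM]-d-h^*e$ satisfies $p_1(x)\equiv0\pmod3$ and $w(x)=w(TM)$. Thus $x=\alpha^*\xi_2$ for a map $\alpha:M\to\MO$.

Let $Z$ be a regular fiber of $h$. The class $h^*e$ is the ramification class of $Z\times\RR P^2$ with index $3$, placed in a tubular neighborhood $Z\times\RR^4$. The manifold $Z$ is orientable of dimension at most three, so $\alpha^*b=w_2(TM)$ vanishes on $Z$. Therefore $\alpha|Z$ is null-homotopic, and we may assume that $\alpha$ sends the tubular neighborhood to the base point. The transverse preimage of the zero section under $\alpha$, with index $2$, is then disjoint from $Z\times\RR P^2$. Their union is the required divisor.
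\end{proof}

We close by showing that these results cannot be improved in three respects. Part~(b) is the type of obstruction found by Brand~\cite{Br}.

\begin{prop}\label{prop:sharp}
Consider monomial branched covers $p:M\to\Sph^d$.
\begin{enumerate}
\item[(a)] If $\ell\leq d/2$ is prime and $M=\CC P^\ell\times(\Sph^1)^{d-2\ell}$, then some index of $p$ is divisible by $\ell$.
\item[(b)] For $d\geq8$ there is an $M$ for which the ramification set is never embedded.
\item[(c)] For $d\geq8r^2$ there is an $M$ for which some point always lies on at least $r$ branches. In particular, $p$ has at least $2^r$ sheets.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $j=\lfloor\ell/2\rfloor$. The cohomology of $M$ is torsion free, so~\eqref{eq:sj} holds integrally. If no index $k$ is divisible by $\ell$, then all the numbers $1-k^{2j}$ are, and by Proposition~\ref{prop:RH} so is $s_j(TM)$. But $s_j(TM)=(\ell+1)x^{2j}$ for a generator $x$ of $H^2(\CC P^\ell;\ZZ)$.

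(b) Let $M$ be the product of a torus and an almost parallelizable $8$-manifold of non-zero signature~\cite{MK}. Rationally $s_1(TM)=0$ and $s_2(TM)\neq0$. For an embedded divisor the classes $u_k=\alpha_k^*u$ satisfy $\alpha_k^*(u^2)=u_k^2$, and $u_ku_l=0$ for $k\neq l$. Multiplying $\sum_l(1-l^2)u_l=0$ by $u_k$ gives $u_k^2=0$. Then~\eqref{eq:sj} yields $s_2(TM)=0$, a contradiction.

(c) If fewer than $r$ branches pass through each point, then $dp\otimes\CC$ has corank less than $2r$ everywhere. By the Thom--Porteous formula~\cite{Po} the class $\det(c_{2r-i+j})_{1\leq i,j\leq2r}$ of $-TM\otimes\CC$ vanishes. Rationally this is a polynomial of degree $8r^2$ in the Pontryagin classes. It is not zero, since only the diagonal contributes the monomial $c_{2r}^{2r}$. Pontryagin numbers are linearly independent~\cite[\S16]{MS}, so the polynomial is non-zero on some closed connected oriented $8r^2$-manifold. Take the product of this manifold with a torus.
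\end{proof}

\end{document}
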